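\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Blocking of modified bootstrap percolation]{Blocking of modified
bootstrap percolation by sparse obstacles and its logarithmic correction in
all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

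\begin{abstract}
For modified bootstrap percolation on $\Z^d$ with threshold $d$, a density $p$
of seeds and a density $q$ of permanent obstacles, we prove that the transition
from growth to blocking occurs at $q$ of exact order $p^d/\log^{d-1}(1/p)$, for
every $d\ge2$. This closes the gaps left by earlier work in dimensions two and
three and determines the scaling in all higher dimensions. For $d\ge3$ the same
law holds for obstacles of any finite shape, and also for the standard rule if
the obstacles contain a cube of side two. The barriers are built along flat
percolation clusters.
\end{abstract}
\maketitle

\section{Introduction and the main result}

We consider a growth process on $\Z^d$, $d\ge2$, which starts from sparse random
seeds and is hindered by sparse random obstacles. We want to know how many
obstacles it takes to stop the growth, and we find the answer up to a constant
factor in every dimension.

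Each site is closed, occupied or empty. Closed and occupied sites never change.
Under the \emph{modified rule}, an empty site $x$ becomes occupied at the next
time step if
\[
 \text{for every $i\in\{1,\dots,d\}$ at least one of $x-e_i$, $x+e_i$ is occupied.}
\]
The \emph{standard rule} asks only that $d$ of the $2d$ neighbours be occupied.
The seeds have density $p$ and the obstacles have density $q$, see
Assumption~\ref{ass}. We speak of \emph{growth} if the probability that the
origin is eventually occupied tends to $1$ as $p\to0$, and of \emph{blocking}
if it tends to $0$. Throughout,
\[
 \lambda:=\log(1/p),\qquad \theta(p):=p^d/\lambda^{d-1}.
\]

Without obstacles both rules fill the lattice for every $p>0$ \cite{Sch}.
Gravner and McDonald \cite{GM} added the obstacles and showed that for the
standard rule in the plane the transition is at $q$ of order $p^2$. The model
also arises in the zero-temperature dynamics of the random field Ising model.
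In that context Ding, Yang and Zhuang \cite{DYZ} obtained blocking on the scale
$p^d$ for the standard rule. For the modified rule the following is known.
\begin{itemize}
\item For $d=2$, Gravner, Holroyd, Lee and Sivakoff \cite{GHLS} prove blocking
for $q\ge \mathrm{const}\cdot p^2/\lambda$ and growth for
$q\le p^2/(\lambda(\log\lambda)^4)$. They ask whether the power of
$\log\lambda$ can be removed.
\item For $d=3$, Gravner, Holroyd and Sivakoff \cite{GHS} prove blocking for
$q>\mathrm{const}\cdot p^3$ and growth for $q=o(p^3/\lambda^3)$.
\item For $d\ge4$, the same authors point out that no power-law condition for
growth is available.
\end{itemize}

As in \cite{GHS}, we allow obstacles that are larger than one site. A
\emph{Bernoulli set} contains each site independently with a fixed probability,
its density.

\begin{assumption}[The random environment]\label{ass}
Fix a finite set $K\subset\Z^d$ with $0\in K$. Let $Z$ (the centres) and $A$
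(the seeds) be independent Bernoulli sets of densities $q$ and $p$. The set of
closed sites is $C:=Z+K$, and the initially occupied set is $A\setminus C$.
\end{assumption}

\begin{remark}
The final occupied set decreases when $q$ or $K$ increases. The usual model is
the case $K=\{0\}$, with $p(1-q)$ in place of $p$. By monotonicity in $q$, this
change of parameter affects only the constants below.
\end{remark}

\begin{theorem}[Critical scaling]\label{thm:main}
Consider the modified rule. Let $d\ge2$ and $K=\{0\}$, or let $d\ge3$ and $K$
be arbitrary. There are constants $0<c_0<c_1$, depending only on $d$ and $K$,
such that the following holds as $p\to0$.
\begin{enumerate}[\upshape(i)]
\item If $q\le c_0\,p^d/\log^{d-1}(1/p)$, then the probability that the origin
lies in an infinite connected set of eventually occupied sites tends to $1$.
\item If $q\ge c_1\,p^d/\log^{d-1}(1/p)$, then the probability that the origin
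is eventually occupied tends to $0$. Moreover, for small $p$, almost surely all
connected sets of eventually occupied sites are finite.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
If $d\ge3$ and $K\supset\{0,1\}^d$, then {\upshape(i)} and {\upshape(ii)} also
hold for the standard rule.
\end{corollary}

The theorem answers the question of \cite{GHLS}, and it shows that neither of
the two bounds for $d=3$ is sharp. Only part (ii) for $d=2$ was known. The
power $d-1$ has a simple origin. A closed site can keep a vertical segment of
length about $1/p$ below it empty. This is the ``chimney'' of \cite{GHLS}.
Among the $1/p$ sites of the chimney there is one from which all $d-1$
horizontal rays avoid seeds for a length of order $\lambda/p$. That site acts
as a closed corner with long edges, so one obstacle in a volume
$\lambda^{d-1}/p^d$ is enough.

The method for turning these corners into a barrier comes from the work of
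Dondl, Scheutzow and Throm \cite{DST} on pinned interfaces. They select one
obstacle per column of boxes along a percolation cluster of less than linear
growth, a refinement of Lipschitz percolation \cite{DDGHS}, and glue together
the local barriers at the selected obstacles. Oriented surfaces were brought to
bootstrap percolation in \cite{GH,GHS}. In \cite{GHS} they are stitched into a
closed shell. We use two parallel copies of a flat cluster to bound an infinite
slab which is stable from both sides, so that no stitching is needed.

Section~\ref{sec:perc} provides the percolation results that we use. The
barrier is built in Section~\ref{sec:barrier}, which proves part (ii).
Section~\ref{sec:growth} proves part (i), first for $d\ge3$ and then for $d=2$.
Section~\ref{sec:concl} lists what remains open.

\subsection*{Notation}
Connectedness refers to nearest neighbours, and $*$-connectedness to
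$\ell^\infty$-neighbours. Distances and diameters are taken in $\ell^\infty$
unless stated otherwise. The order on $\Z^d$ is coordinatewise, and
$\one=(1,\dots,1)$. The letter $\kappa$ denotes constants which depend only on
$d$ and $K$ and may change from line to line. We always assume $p$ to be small.

A set $S$ \emph{holds $x$ in direction $i$} if $x-e_i,x+e_i\in S$. A site is
\emph{vacant} if it is never occupied under the modified rule. Let $U$ be the
set of vacant sites and $V:=U\setminus C$. Then
\begin{equation}\label{eq:stable}
 V\cap A=\emptyset,\qquad\text{$U$ holds every $x\in V$ in some direction.}
\end{equation}
Conversely, by induction on time, a set which contains no seed and holds each
of its non-closed sites in some direction is contained in $U$.

\section{Flat clusters and small clusters}\label{sec:perc}

Put $H(k):=\lceil\sqrt k\,\rceil$ and note that $H(k)\le k$. We quote two
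results. The first is a special case of \cite[Theorem 2.1]{DST}, where $H$ may
even grow logarithmically. The second is from \cite{LSS}.

\begin{theorem}\label{thm:flat}
There is $\rho=\rho(d)<1$ such that, for a Bernoulli set
$\mathcal O\subset\Z^{d-1}\times\Z$ of density $\rho$, almost surely some
function $\Lambda\colon\Z^{d-1}\to\{1,2,\dots\}$ satisfies
\[
 (y,\Lambda(y))\in\mathcal O,\qquad |\Lambda(y)-\Lambda(y')|\le H(|y-y'|_1)
 \qquad\text{for all }y,y'.
\]
\end{theorem}

We always take the pointwise smallest such function.

\begin{theorem}\label{thm:lss}
For all $k$ and $\rho<1$ there is $\eta>0$ such that every $k$-dependent random
subset of $\Z^d$ which contains each site with probability at least $1-\eta$
can be coupled so as to contain a Bernoulli set of density $\rho$.
\end{theorem}

For part (i) we also need to know that a rule with one direction to spare is
not stopped by a small constant density of obstacles. This is a form of a
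statement conjectured by Morris \cite[Conjecture 4.6]{Mor}, and for $d=3$ it
corresponds to the theorem of Gravner and Holroyd \cite{GH}. It serves here as
a tool, and we prove the version that we need.

\begin{proposition}\label{prop:spare}
There is $q_0=q_0(d)>0$ with the following property. Let $\cC$ and $\cA$ be
independent Bernoulli subsets of $\Z^d$, with densities $q_0$ and $p'>0$. There
is a set $\cD$, determined by $\cC$, such that
\begin{enumerate}[\upshape(i)]
\item a given site lies in a $*$-connected subset of $\cD$ of diameter at least
$n$ with probability at most $e^{-n}$;
\item almost surely $\cD$ contains every set $\cU$ which satisfies
$\cU\cap\cA\subset\cC$ and holds each site of $\cU\setminus\cC$ in at least two
directions.
\end{enumerate}
\end{proposition}

For $\sigma\in\{\pm1\}^d$ let $\cD_\sigma$ be the smallest superset of $\cC$
that contains $x$ whenever it contains $x-\sigma_ie_i$ for two values of $i$.
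Set $\cD:=\bigcup_\sigma\cD_\sigma$, and let $\overline\cD$ be the set of sites
within distance $1$ of $\cD$. A \emph{cluster} is a $*$-connected component of
$\overline\cD$. The next lemma is a version of Toom's contour argument
\cite{Too}, in the form with poles due to Berman and Simon \cite{BS}.

\begin{lemma}\label{lem:toom}
Every $x\in\cD$ lies in a finite $*$-connected set $\Gamma$ with
$|\Gamma|\le(d+1)|\Gamma\cap\cC|$.
\end{lemma}

\begin{proof}
By symmetry let $x\in\cD_{\one}$. Put $\phi_i(y):=dy_i-\sum_jy_j$. Then
$\sum_i\phi_i=0$, and $\phi_i(y-e_j)=\phi_i(y)+1$ for $j\ne i$. Call a finite
set $P$ \emph{tame} if any $v_1,\dots,v_d\in P$ lie in a $*$-connected
$\Gamma\subset P$ with
\begin{equation}\label{eq:tame}
 |\Gamma|+\sum_i\phi_i(v_i)\le(d+1)|\Gamma\cap\cC|-d .
\end{equation}
A single site of $\cC$ is tame. Two operations preserve tameness.

(a) Let $P$ be tame and let $y\notin P$ have two neighbours of the form $y-e_j$
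in $P$. Then $P\cup\{y\}$ is tame. Indeed, suppose that some of the $v_i$ equal
$y$. Replace each such $v_i$ by a site $y-e_j\in P$ with $j\ne i$. This raises
the sum in \eqref{eq:tame} by at least $1$, which pays for adding $y$ to the
resulting set $\Gamma$.

(b) Let $P,P'$ be disjoint and tame, and let $y\in P$, $y'\in P'$ satisfy
$y-y'=e_a-e_b$. Then $P\cup P'$ is tame. Indeed, let $I:=\{i:v_i\in P\}$. We
may assume that $I$ and its complement are nonempty. Apply \eqref{eq:tame} in
$P$ with $v_i$ replaced by $y$ for $i\notin I$, and in $P'$ with $v_i$ replaced
by $y'$ for $i\in I$. The union of the two resulting sets is $*$-connected. The
two sums add up to
\[
 \sum_i\phi_i(v_i)+\sum_{i\in I}\bigl(\phi_i(y')-\phi_i(y)\bigr)
 \ge\sum_i\phi_i(v_i)-d,
\]
so adding the two inequalities gives \eqref{eq:tame} for the union.

The site $x$ is generated from finitely many sites of $\cC$ by adding new sites
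one at a time. Start from the partition into singletons. At each step, merge
the classes of the two generating neighbours by (b) if they differ, and then
add the new site by (a). Thus $x$ lies in a tame set. Now take
$v_1=\dots=v_d=x$.
\end{proof}

\begin{lemma}\label{lem:tail}
If $q_0$ is small, a given site lies in a cluster of diameter at least $n$ with
probability at most $e^{-n}$.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be in one cluster, with $|x-y|_\infty\ge n/2$. The set
$\overline\cD$ is covered by the $1$-neighbourhoods $\overline\Gamma$ of the
sets in Lemma~\ref{lem:toom}. Take a shortest sequence
$\overline\Gamma_1\ni x,\dots,\overline\Gamma_k\ni y$ in which consecutive
members have $*$-connected union. Members that are not consecutive are then
disjoint. Hence their union $G$ is $*$-connected, contains $x$, and satisfies
$n/2+1\le|G|\le\beta|G\cap\cC|$ with $\beta:=2\cdot3^d(d+1)$. At most
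$(3^de)^j$ $*$-connected sets of size $j$ contain $x$. The probability is
therefore at most $\sum_{j\ge n/2+1}(2\cdot3^de\,q_0^{1/\beta})^j$, which is at
most $e^{-n}$ for small $q_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spare}]
Part (i) follows from Lemma~\ref{lem:tail}. For (ii) we grow boxes face by
face, as in \cite{Sch}.

A \emph{near-cube} is a box whose sides have at least two sites and differ in
length by at most one. Its \emph{size} is its shortest side. Let $\Phi$ be a
$k$-dimensional face of a near-cube $Q$, where $1\le k\le d$. Call $(Q,\Phi)$
\emph{fillable} if
\[
 \cU\cap(Q\setminus\Phi)\subset\cD\quad\Longrightarrow\quad\cU\cap Q\subset\cD
\]
for every $\cU$ which satisfies the two conditions in (ii) at the sites of $Q$.
This event depends only on the intersections of $\cA$, $\cC$ and $\cD$ with
$Q$, and it is increasing in $\cA$. Let $\varepsilon_k(n)$ be the largest
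probability that such a pair with $Q$ of size $n$ is not fillable. We show by
induction on $k$ that $\varepsilon_k(n)$ decays faster than any power of $n$.
For $k=d$ we have $\Phi=Q$, and (ii) then follows from the Borel--Cantelli
lemma.

Let $k=1$, and suppose that no cluster meets two opposite facets of $Q$. By
Lemma~\ref{lem:tail} this fails with probability at most $(n+1)^de^{1-n}$.
Assume $\cU\cap(Q\setminus\Phi)\subset\cD$. A site of
$(\cU\cap\Phi)\setminus\cC$ is held in a direction transversal to $\Phi$, so it
has a neighbour in $\cU\cap(Q\setminus\Phi)$. Hence
$\cU\cap Q\subset\overline\cD$, and a connected component $P$ of $\cU\cap Q$
does not meet two opposite facets. We can thus choose $\sigma$ with
$P-\sigma_ie_i\subset Q$ for all $i$. Every $x\in P\setminus\cC$ then has two
neighbours $x-\sigma_ie_i$ in $P$. Induction on $\sigma\cdot x$ gives
$P\subset\cD_\sigma$. So the pair is fillable.

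Let $k\ge2$, and let $Q_0\subset Q$ be a cube of side $h\ge2$ that meets
$\Phi$. Fix near-cubes $Q_0\subset Q_1\subset\dots\subset Q_r=Q$, each obtained
from the previous one by adding one layer. Each size occurs at most $d$ times.
The set $\Phi_t:=(Q_t\setminus Q_{t-1})\cap\Phi$ is either empty or a
$(k-1)$-dimensional face of $Q_t$, and
\[
 Q_t\setminus\Phi_t\subset Q_{t-1}\cup(Q\setminus\Phi).
\]
Let $F(Q_0)$ be the event that all pairs $(Q_t,\Phi_t)$ with
$\Phi_t\ne\emptyset$ are fillable. If $F(Q_0)$ holds and $(Q_0,Q_0\cap\Phi)$ is
fillable, then induction on $t$ shows that $(Q,\Phi)$ is fillable. Also
\[
 \P\bigl(F(Q_0)^c\bigr)\le d\sum_{j\ge h}\varepsilon_{k-1}(j).
\]
Choose $h_0$ for which this bound is at most $1/2$. A pair whose cube lies in
$\cA$ is fillable, and $F(Q_0)$ is increasing in $\cA$. Hence every pair with a
$k$-dimensional face and size at least $h_0$ is fillable with probability at
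least $\gamma:=(p')^{h_0^d}/2$.

Now let $n$ be large and $h:=\lfloor\sqrt n\rfloor$. Choose
$J:=\lfloor n/(4h)\rfloor$ cubes $Q^1,\dots,Q^J\subset Q$ of side $h$ which
meet $\Phi$ and have mutual distances greater than $2h$. Let $G_i$ be the event
that $(Q^i,Q^i\cap\Phi)$ is fillable. Let $G_i'$ be the same event after all
sites of $\cC$ at distance greater than $h$ from $Q^i$ have been deleted. The
events $G_i'$ are independent. A site of $\cD$ is generated by sites of $\cC$
in its own cluster. So $G_i$ and $G'_i$ agree for all $i$ unless a cluster of
diameter at least $h$ meets $Q$, which has probability at most $(n+1)^de^{-h}$.
In particular $\P(G_i')\ge\gamma/2$ for large $n$. We conclude that
\[
 \varepsilon_k(n)\le(n+1)^de^{-h}+(1-\gamma/2)^J
 +Jd\sum_{j\ge h}\varepsilon_{k-1}(j),
\]
which completes the induction.
\end{proof}

\section{Construction of the barrier}\label{sec:barrier}

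In this section $d\ge2$ is arbitrary, and by monotonicity we may take
$K=\{0\}$. We first describe sets which stay vacant apart from small holes. We
then split $\Z^d$ into wide, thin blocks that are likely to contain a corner
supported by a chimney. Theorem~\ref{thm:flat} gives a tilted layer of such
blocks. The orthants at the corners on its two sides enclose a slab, and $2^d$
of these slabs surround the origin.

\begin{definition}
A site is \emph{clean} if there is no seed within distance $2d$ of it. It is
\emph{sparse} if there are at most $d$ seeds within distance $4d$ of it. A set
$S$ is a \emph{frame} if every $x\in S$ is sparse and satisfies one of the
following conditions:
\begin{enumerate}[\upshape(F1)]
\item $S$ holds $x$ in at least two directions;
\item $x$ is clean, and either $x$ is closed or $S$ holds $x$ in some direction.
\end{enumerate}
\end{definition}

A union of frames is a frame. The following lemma is a variant of
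\cite[Proposition 4]{GHS}, and its proof uses the merging of rectangles from
\cite{AL}.

\begin{lemma}\label{lem:frame}
The clean sites of a frame $S$ are vacant. Every connected set of eventually
occupied sites in $S$ has at most $(2d)^d$ elements.
\end{lemma}

\begin{proof}
Call a finite set $P\subset A\cap S$ \emph{tight} if its bounding box has
$\ell^1$-diameter at most $2(|P|-1)$. Since the sites of $S$ are sparse, no
tight set has between $d+1$ and $2d$ elements. If the bounding boxes of two
disjoint tight sets have $\ell^1$-distance at most $2$, then their union is
tight. Take a partition of $A\cap S$ into tight sets of at most $d$ elements
which cannot be coarsened to another such partition. It exists by Zorn's lemma.
By the two preceding observations, its bounding boxes have mutual
$\ell^1$-distance at least $3$. Let $W$ be their union.

A site outside $W$ has at most one neighbour in $W$. A clean site is neither in
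$W$ nor adjacent to it. By (F1) and (F2), the set $S\setminus W$ therefore
holds each of its non-closed sites in some direction. It contains no seed, so
it is vacant. Both claims follow.
\end{proof}

Set $T:=6d$ and fix an integer $J$ with $J-H(J)>T$. Given $\delta>0$, let
$L_1=\dots=L_{d-1}$ be the least odd integer above $\delta\lambda/p$, and let
$L_d$ be the least odd integer above $\delta/p$. The blocks are
\[
 B_b:=\{x\in\Z^d:|x_i-L_ib_i|<L_i/2\text{ for all }i\},\qquad b\in\Z^d .
\]

\begin{definition}
A site $a\in B_b$ is an \emph{upper anchor} if there is $t\ge1$ such that
$a+te_d$ is a closed site of $B_b$ and all of the sites
\[
 a+ue_d\quad(0\le u\le t),\qquad a-ue_i\quad(0\le u\le JL_i,\ 1\le i\le d)
\]
are clean. The sites $a+ue_d$, $1\le u\le t$, form its \emph{chimney}. A
\emph{lower anchor} is defined in the same way with every $e_i$ replaced by
$-e_i$. A block is \emph{good} if it contains an upper and a lower anchor and
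all its sites are sparse.
\end{definition}

\begin{lemma}\label{lem:good}
For every $\eta>0$ there are $\delta$ and $c_1$ such that a block is good with
probability at least $1-\eta$ whenever $q\ge c_1\theta(p)$ and $p$ is small.
\end{lemma}

\begin{proof}
A block contains a site that is not sparse with probability at most
$\kappa L_1^{d-1}L_d\,p^{d+1}$, which tends to $0$. By symmetry it remains to
find an upper anchor.

The upper half of the block, with respect to $e_d$, has at least
$\delta^d/(3\theta(p))$ sites. It contains a closed site except with
probability $\exp(-c_1\delta^d/3)$. Condition on $Z$ and fix such a site $z$.
The segment from $z$ to $z-(J+1)L_de_d$ is clean except with probability
$\kappa\delta$.

On this segment choose at least $L_d/(20d)$ sites $a$ in the lower half of the
block, at mutual distances greater than $4d$. For each of them consider the
event that all sites $a-ue_i$ with $i<d$ and $0\le u\le JL_i$ are clean. These
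events are independent. Each has probability at least
$(1-p)^{\kappa L_1}\ge p^{1/2}$ if $\delta$ is small. All of them fail with
probability at most $\exp(-p^{1/2}L_d/(20d))$, which tends to $0$. Now choose
$\delta$ small and then $c_1$ large.
\end{proof}

\begin{proposition}\label{prop:slab}
There are $\delta$ and $c_1$ such that the following holds for
$q\ge c_1\theta(p)$ and small $p$. There is a random function $\Lambda$ as in
Theorem~\ref{thm:flat}, whose law depends only on $d$, and almost surely a
frame $S$ which contains every block $B_b$ with $|g(b)|\le4d$, where
\[
 g(b):=b_1+\dots+b_d-\Lambda(b_1,\dots,b_{d-1}).
\]
\end{proposition}

\begin{proof}
Call $(y,k)\in\Z^{d-1}\times\Z$ open if all blocks $B_b$ with
$(b_1,\dots,b_{d-1})=y$ and $|b_1+\dots+b_d-k|\le T$ are good. The range of
dependence of the open set depends only on $d$. Lemma~\ref{lem:good} and
Theorems~\ref{thm:lss} and~\ref{thm:flat} thus provide $\delta$, $c_1$ and
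$\Lambda$ such that all blocks with $|g(b)|\le T$ are good.

We have $g(b+e_d)=g(b)+1$ and $0\le g(b+e_i)-g(b)\le2$ for all $i$. In
particular $g$ is nondecreasing. The flatness of $\Lambda$ gives
\begin{equation}\label{eq:drop}
 g(b-Je_i)\le g(b)-J+H(J)<g(b)-T\qquad(1\le i\le d).
\end{equation}
For a site $x\in B_b$ write $g[x]:=g(b)$. Choose an upper anchor $a^+(b)$ in
every block with $g(b)=T$, and a lower anchor $a^-(b)$ in every block with
$g(b)=-T$. Put
\[
 S^+:=\bigcup_{g(b)=T}\{x:x\le a^+(b)\},\qquad
 S^-:=\bigcup_{g(b)=-T}\{x:x\ge a^-(b)\}.
\]
Let $S$ consist of $S^+\cap S^-$ and the chimneys of the chosen anchors.

If $g(b)\le4d$, then $g(b+\one)\le T$, so $g(b+\one+te_d)=T$ for some $t\ge0$.
The anchor of that block dominates every site of $B_b$. Together with the
monotonicity of $g$, and by symmetry, this gives
\begin{gather*}
 \{x:g[x]\le4d\}\subset S^+\subset\{x:g[x]\le T\},\\
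 \{x:g[x]\ge-4d\}\subset S^-\subset\{x:g[x]\ge-T\}.
\end{gather*}
So $S$ contains the required blocks and the chosen anchors. It lies in good
blocks, and hence its sites are sparse. The sites of the chimneys satisfy (F2).

Let $x\in S^+\cap S^-$, and by symmetry assume $g[x]\ge0$. Then all neighbours
of $x$ lie in $S^-$. Choose $a=a^+(b)$ with $x\le a$. The set $S$ holds $x$ in
every direction $i$ with $x_i<a_i$. If there are two such directions, (F1)
holds. If there is exactly one, then $x=a-ue_i$, and $u<JL_i$ by
\eqref{eq:drop} because $g[x]\ge0$. So $x$ is clean and (F2) holds. If $x=a$,
then $x$ is clean, $x-e_d\in S$, and $x+e_d$ lies in the chimney. So (F2) holds
again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\upshape(ii)}]
Apply Proposition~\ref{prop:slab} to the $2^d$ reflections of the
configuration. For each $\tau\in\{\pm1\}^d$ we obtain a frame $S_\tau$ which
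contains all blocks with $|g_\tau(b)|\le4d$, where
\[
 g_\tau(b):=\tau\cdot b-\Lambda_\tau(\tau_1b_1,\dots,\tau_{d-1}b_{d-1}).
\]
Let $G$ be the union of the blocks with $g_\tau(b)\le0$ for all $\tau$. It
contains the origin, since $g_\tau(0)\le-1$. Every block of $G$ satisfies
\[
 |b|_1\le\max_\tau\Lambda_\tau(0)+H(|b|_1).
\]
So the number of blocks in $G$ is finite, and it is tight as $p\to0$. With
probability tending to $1$, all sites of $G$ are therefore sparse and the
origin is clean. A block adjacent to $G$ but not in $G$ has
$g_\tau\in\{1,2\}$ for some $\tau$, so it lies in $S_\tau$. On the event just
described, $G\cup\bigcup_\tau S_\tau$ is thus a frame, and the origin is vacant
by Lemma~\ref{lem:frame}.

An infinite self-avoiding path from the origin leaves $G$. It therefore visits
a block with $g_\tau\in\{0,1\}$ for some $\tau$. During its next $L_d$ steps it
stays in blocks with $|g_\tau|\le2d+1$, and hence in $S_\tau$. By
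Lemma~\ref{lem:frame} it cannot consist of eventually occupied sites once
$L_d>(2d)^d$. Translation invariance gives the last claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}, given Theorem~\ref{thm:main}]
Part (i) holds because the standard rule occupies more sites. For (ii), call
$2x+\{0,1\}^d$ the cell of $x$. Declare $x$ closed if $2x\in Z$, and a seed if
its cell meets $A$. This is an environment as in Assumption~\ref{ass} with
point obstacles, with densities $q$ and $p'\in[p,2^dp]$. Let $U'$ be the union
of the cells of its vacant sites, for the modified rule.

A non-closed site of $U'$ is not a seed. It has at most one neighbour outside
$U'$ in each direction, and by \eqref{eq:stable} none in some direction. So it
has at most $d-1$ neighbours outside $U'$. Hence the standard rule never
occupies a site of $U'$. Now apply Theorem~\ref{thm:main}\,(ii) to the new
environment.
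\end{proof}

\section{Elimination of the obstacles}\label{sec:growth}

We turn to part (i). For $d\ge3$ we remove the obstacles of a block one at a
time, in a suitable order, and then apply Proposition~\ref{prop:spare} to the
blocks. The removal of surrounded obstacles is an idea of \cite{GHLS}, and the
passage to blocks with a lower threshold is from \cite{GHS}. For $d=2$ such an
order need not exist, and we count contours instead.

By monotonicity let $q=c_0\theta(p)$ with $c_0\le1$, and let $K=[-s,s]^d$,
where $s=0$ if $d=2$. The obstacle of a centre $z$ is $O_z:=z+K$. Write
$A=A_1\cup A_2$ with independent Bernoulli sets, where $A_1$ has density $p/2$.
From now on only the sites of $A_1$ are called seeds. Put
\[
 m:=\lceil2(d+1)\lambda/p\rceil .
\]
A given set of $m$ sites contains no seed with probability at most $p^{d+1}$.

Let $\ell(z)$ be the least integer $\ell>s$ such that every axis-parallel line
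meeting $O_z$ contains, on each side of $O_z$, a seed within distance $\ell$ of
$z$. It is independent of $Z$, and $\P(\ell(z)>s+t)\le\kappa e^{-pt/2}$. Hence
\begin{equation}\label{eq:mom}
 \E\,\ell(z)^j\le\kappa p^{-j}\qquad(1\le j\le d).
\end{equation}
Set $N_z:=\{x:x\le z+\ell(z)\one\}$. An obstacle \emph{touches} a set if it
contains a neighbour of one of its sites.

\begin{lemma}\label{lem:elim}
Let $z$ be a centre and let $Y\subset V\cap N_z$ be finite. Suppose that every
vacant site of $N_z$ adjacent to $Y$ belongs to $Y\cup O_z$. Then $O_z$ does
not touch $Y$.
\end{lemma}

\begin{proof}
By \eqref{eq:stable}, each $y\in Y$ has a vacant neighbour $y-e_i$, and this
neighbour lies in $Y\cup O_z$. Since $Y$ is finite, repeated descent ends in
$O_z$. Hence $y\ge z-s\one$ for all $y\in Y$. If $O_z$ touches $Y$, then for
some $i$ the set $Y$ meets
\[
 T_i:=\{x:\ s<x_i-z_i\le\ell(z),\ |x_j-z_j|\le s\text{ for }j\ne i\}.
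\]
Choose $x\in Y\cap T_i$ with minimal $\sum_{j\ne i}x_j$, and let $I$ be the
segment of $T_i$ through $x$ in direction $i$. Let $y\in Y\cap I$ and $j\ne i$.
The site $y-e_j$ is not in $O_z$. It is not in $Y$ either, by minimality and
because $Y\subset\{x\ge z-s\one\}$. So it is not vacant, and $U$ holds $y$ in
direction $i$. It follows that $I\subset Y$. This is impossible, since $I$
contains a seed.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $P$ be a finite connected component of $U$. If
$|z-z'|_\infty>3d\,\ell(z)$ for all distinct centres whose obstacles meet $P$,
then $P\subset C$.
\end{lemma}

\begin{proof}
Suppose that $P\cap V\neq\emptyset$. By \eqref{eq:stable}, a minimal site of
$P\cap V$ has a closed neighbour. Among the centres whose obstacles touch
$P\cap V$, choose $z$ with minimal coordinate sum. Put $Y:=P\cap V\cap N_z$.
Then $O_z$ touches $Y$.

If another obstacle $O_{z'}$ touches $Y$, then
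$z'_j-z_j\le\ell(z)+s+1\le2\ell(z)$ for all $j$. By assumption one of these
differences is less than $-3d\,\ell(z)$. Their sum is then negative, contrary
to the choice of $z$. So Lemma~\ref{lem:elim} applies and gives a
contradiction.
\end{proof}

Let $d\ge3$, and partition $\Z^d$ into cubic blocks of side $n:=3m$.

\begin{definition}
A block $Q$ is \emph{passable} if
\begin{enumerate}[\upshape(a)]
\item every axis-parallel segment of $m$ sites in $Q$ contains a seed;
\item $z+[-\ell(z),\ell(z)]^d\subset Q$ for every centre $z$ within distance
$s+1$ of $Q$;
\item $\max_{j\ne i}|z_j-z_j'|>3d\,\ell(z)$ for all distinct centres
$z,z'\in Q$ and all $i$.
\end{enumerate}
It is \emph{clear} if it is passable and $V\cap Q=\emptyset$.
\end{definition}

By (b), all sites on the facets of a clear block are eventually occupied.

\begin{lemma}\label{lem:pass}
The passable blocks form a $1$-dependent set which is independent of $A_2$. A
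block fails to be passable with probability at most $\kappa c_0+o(1)$.
\end{lemma}

\begin{proof}
The event depends only on $A_1\cap Q$ and on the centres within distance $s+1$
of $Q$. Condition (a) fails with probability at most $dn^dp^{d+1}=o(1)$. Summing
over the distance of $z$ from the boundary and using \eqref{eq:mom}, we see
that (b) fails with probability at most
\[
 \kappa\,q\,n^{d-1}\,\E\,\ell(0)\le\kappa c_0 .
\]
Condition (c) fails with probability at most
\[
 \kappa\,q^2n^{d+1}\,\E\,\ell(0)^{d-1}\le\kappa c_0^2\lambda^{3-d}\le\kappa c_0 .
\]
The last step uses $d\ge3$.
\end{proof}

\begin{lemma}\label{lem:spread}
A passable block which has clear neighbours in $d-1$ different coordinate
directions is clear.
\end{lemma}

\begin{proof}
By symmetry let $Q=[1,n]^d$, and let $Q-ne_j$ be clear for all $j<d$. We first
show the following.
\begin{enumerate}
\item[($*$)] Let $R=\prod_{j<d}[1,b_j]\times I$ be a box in $Q$ with
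$|I|\ge m$. If no obstacle touches $V\cap R$, then $V\cap R=\emptyset$.
\end{enumerate}
Otherwise choose $x\in V\cap R$ with minimal $x_1+\dots+x_{d-1}$. Let
$y\in V\cap R$ be on the vertical line through $x$, and let $j<d$. The site
$y-e_j$ is not closed. It is not in $V$, by minimality or because it lies in a
clear block. So $U$ holds $y$ in direction $d$, and $y\pm e_d\in V$. The whole
vertical segment of $R$ through $x$ thus lies in $V$, contrary to (a).

Suppose now that $V\cap Q\ne\emptyset$. By ($*$) some obstacle touches
$V\cap Q$, and by (b) all such obstacles have their centres in $Q$. Among these
centres choose $z$ with minimal $z_1+\dots+z_{d-1}$, and put
\[
 R:=\{x\in Q:x_j\le z_j+\ell(z)\text{ for all }j<d\}.
\]
If another obstacle $O_{z'}$ touches $V\cap R$, then $z'_j-z_j\le2\ell(z)$ for
all $j<d$. By (c) one of these differences is less than $-3d\,\ell(z)$, so
their sum is negative. This contradicts the choice of $z$. Hence only $O_z$
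touches $V\cap R$.

After reflecting the last coordinate if necessary, we have $z_d\ge n/2>m+s+1$.
Then ($*$) shows that $V\cap R$ has no site with $x_d\le m$. Put
$Y:=V\cap Q\cap N_z$, which is a subset of $R$. A vacant neighbour of $Y$ in
$N_z$ lies in $Q$. Indeed, it cannot be below $Q$ by what we just showed, it
cannot be on a facet of one of the clear neighbours, and
$z+\ell(z)\one\in Q$. It therefore belongs to $Y\cup O_z$. By
Lemma~\ref{lem:elim}, $O_z$ does not touch $Y$. But $O_z$ touches $V\cap Q$ and
all its neighbours lie in $N_z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\upshape(i)} for $d\ge3$]
Identify the blocks with the sites of $\Z^d$. Fix $c_0$ so small that, by
Lemma~\ref{lem:pass} and Theorem~\ref{thm:lss}, the blocks that are not
passable are contained in a Bernoulli set $\cC$ of density $q_0$. We may take
$\cC$ independent of $A_2$. Let $\cA$ be the set of blocks contained in $A_2$,
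and let $\cU$ be the set of blocks that are not clear. Then
$\cU\cap\cA\subset\cC$. By Lemma~\ref{lem:spread}, $\cU$ holds each block of
$\cU\setminus\cC$ in at least two directions. Proposition~\ref{prop:spare}
gives $\cU\subset\cD$ almost surely.

Fix $M\ge1$, and let $\Delta_M$ be the union of the blocks within block
distance $M$ of the block of the origin. Consider three events.
\begin{enumerate}[\upshape(E1)]
\item No connected set of blocks in $\cU$ that meets $\Delta_M$ has diameter
$M$ or more. This fails with probability at most $(2M+1)^de^{-M}$.
\item An infinite path of clear blocks starts in $\Delta_M$. If this fails,
then within a coordinate plane a $*$-circuit in $\cU$ surrounds $\Delta_M$.
That has probability at most $\sum_{k>M}e^{-k}$.
\item The origin is not closed, and $|z-z'|_\infty>3d\,\ell(z)$ for all
distinct centres in $\Delta_{3M}$. By \eqref{eq:mom} this fails with
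probability at most
\[
 \kappa q+\kappa q^2(Mn)^dp^{-d}\le\kappa q+\kappa M^d\lambda^{2-d}.
\]
\end{enumerate}
Assume all three, and let $P$ be a component of $U$ that meets $\Delta_M$. If
$P$ meets a clear block, then it cannot cross the facets of that block, so
$P\subset C$. Otherwise $P\subset\Delta_{2M}$ by (E1), and $P\subset C$ by
Lemma~\ref{lem:finite}. Thus every non-closed site of $\Delta_M$ is eventually
occupied, and so is every non-closed site of the path in (E2).

In $\Delta_M$ and in each clear block the obstacles are small, well separated
cubes. So the non-closed sites there form connected sets, and these sets are
joined through the facets of the clear blocks. The origin therefore lies in an
infinite occupied connected set. Let $p\to0$ and then $M\to\infty$.
\end{proof}

For $d=2$ the bound on condition (c) diverges. We use instead the fact that the
left and right turns of a contour nearly balance. From now on $d=2$, and we
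replace $\ell(z)$ by $\min\{\ell(z),m\}$.

\begin{definition}
A \emph{chain} consists of closed sites $z_1,\dots,z_k$, no two of them in the
same row or column, and integers $t_1,\dots,t_{k-1}\ge1$ with the following
property. With $w_j:=\ell(z_j)+\ell(z_{j+1})+1$, the absolute values of the two
coordinates of $z_{j+1}-z_j$ are
\begin{itemize}
\item both at most $w_j$, if $t_j=1$;
\item at most $w_j$ and at most $m$, in some order, if $t_j=2$;
\item both at most $t_jm$, if $t_j\ge3$.
\end{itemize}
Its \emph{excess} is $\sum_j(t_j-2)$.
\end{definition}

\begin{lemma}\label{lem:chain}
If $c_0$ is small, then for all $k\ge1$ and $\nu\in\Z$ the probability that a
given site is the first site of a chain with $k$ sites and excess at most $\nu$
is at most $\kappa q\lambda^\nu2^{-k}$.
\end{lemma}

\begin{proof}
Fix sites $z_1,\dots,z_k$ in distinct rows and columns, and integers $u_j\ge1$.
If $\lceil p\,\ell(z_j)\rceil=u_j$, then in one of the four directions from
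$z_j$ the first $\lfloor(u_j-1)/p\rfloor$ sites are not seeds. Fix these
directions. The horizontal segments are disjoint, the vertical ones are
disjoint, and one of the two families has at least half of the total length.
Hence
\[
 \P\bigl(z_j\in C\text{ and }\lceil p\,\ell(z_j)\rceil=u_j\text{ for all }j\bigr)
 \le\prod_{j=1}^k7q\,e^{-u_j/4}.
\]
Given the $u_j$, we have $w_j\le3u_ju_{j+1}/p$. So for $t_j=t$ the number of
possible values of $z_{j+1}-z_j$ is at most
\[
 \kappa\,(u_ju_{j+1})^2\,p^{-2}\,t^2\lambda^{\min\{t-1,2\}}.
\]
Multiply by $\lambda^{\nu-\sum_j(t_j-2)}\ge1$ and sum over all $t_j$ and $u_j$.
Since
\[
 \sum_{t\ge1}t^2\lambda^{\min\{t-1,2\}-(t-2)}\le\kappa\lambda,\qquad
 \sum_{u\ge1}u^4e^{-u/4}<\infty,
\]
the probability is at most
$\kappa q\lambda^\nu(\kappa q\lambda p^{-2})^{k-1}
=\kappa q\lambda^\nu(\kappa c_0)^{k-1}$.
\end{proof}

Put $N:=m\lceil\lambda\rceil$. Call a square $Q$ of side $3N$ \emph{regular} if
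\begin{itemize}
\item any two closed sites of $Q$ differ by at least $2$ in both coordinates;
\item no seed of $Q$ is closed;
\item every axis-parallel segment of $m$ sites in $Q$ contains a seed.
\end{itemize}
This fails with probability at most $\kappa(q^2N^3+qpN^2+N^2p^3)=o(1)$.

Regard sites as unit squares, and consider the edges that separate a vacant
site of a regular square $Q$ from an eventually occupied site of $Q$. No
$2\times2$ checkerboard occurs, because by \eqref{eq:stable} both of its vacant
sites would be closed. So these edges form disjoint simple curves, each of them
closed or joining two boundary points of $Q$. We call them \emph{contours} and
orient them with the vacant side on the left. The boundary of a single site is
a \emph{trivial} contour.

\begin{lemma}\label{lem:contour}
Let a nontrivial contour in a regular square make $\mathsf l$ left turns and
$\mathsf r$ right turns. Its straight segments are shorter than $m$. Its left
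turns occur at closed sites $z_1,\dots,z_k$, where $\mathsf l\le2k$. If
$k\ge1$, these sites form a chain with $\sum_jt_j\le\mathsf r$.
\end{lemma}

\begin{proof}
The sites along the left of a segment are vacant, so they are not seeds. This
bounds the length. At a left turn, the vacant site inside the corner has
occupied neighbours in both directions, so it is closed by \eqref{eq:stable}.
If left turns occur at two opposite corners of one site, the contour is
trivial. Thus each closed site accounts for at most one left turn or two
consecutive ones. List the sites that occur in their order along the contour,
and let $t_j$ be the number of right turns between $z_j$ and $z_{j+1}$.

We have $t_j\ge1$, since otherwise $z_j$ and $z_{j+1}$ would share a row or a
column. The contour runs from a corner of $z_j$ to a corner of $z_{j+1}$ along
$t_j+1$ segments, which are alternately horizontal and vertical. The sites
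along the first segment start with $z_j$, so its length is at most $\ell(z_j)$.
In the same way the last segment has length at most $\ell(z_{j+1})$. The three
conditions in the definition of a chain follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\upshape(i)} for $d=2$]
Fix $c_0$ as in Lemma~\ref{lem:chain}. Partition $\Z^2$ into blocks $B_b$ of
side $N$, with $0\in B_0$, and let $Q_b$ be the $3\times3$ array of blocks
centred at $B_b$. Call $b$ \emph{passable} if $Q_b$ is regular and contains no
chain with at least $\lambda/5$ sites and excess at most $12$. Since
$qN^2\le\kappa\lambda^3$, Lemma~\ref{lem:chain} shows that this fails with
probability at most
\[
 o(1)+\kappa\lambda^{15}2^{-\lambda/5}=o(1).
\]
The passable sites have a bounded range of dependence and are independent of
$A_2$. By Theorem~\ref{thm:lss}, the site $0$ lies in an infinite connected set
of passable sites with probability tending to $1$.

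Let $b$ be passable. A closed contour has $|\mathsf l-\mathsf r|=4$. Any other
contour in $Q_b$ can be closed along the boundary with at most six further
turns. So $\mathsf r\le2k+10$ in all cases. The chain of the contour then has
excess at most $12$, which forces $k<\lambda/5$. The contour has at most
$4k+11$ segments, so its diameter is less than $N-1$. One of its two sides in
$Q_b$ thus lies in its bounding rectangle. A connected vacant set and a
connected occupied set are always separated by some contour. Hence they cannot
both have diameter at least $N-1$ in $Q_b$.

Call $b$ \emph{clear} if it is passable and $Q_b$ contains no connected vacant
set of diameter at least $N-1$. In that case, by planar duality and the absence
of checkerboards, each of the six strips of three blocks in $Q_b$ is crossed
the long way by an eventually occupied path. Neighbouring squares share a
strip. So, by the previous paragraph, every passable neighbour of a clear site
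is clear. A passable site with $Q_b\subset A_2$ is clear, and almost surely
every infinite connected set of passable sites contains such a site.

With probability tending to $1$, therefore, $0$ lies in an infinite connected
set of clear sites. The crossings then form an infinite occupied connected set
which contains a circuit in $Q_0$ around $B_0$. Suppose that the origin does
not belong to the occupied component of this set. Then it is vacant or
surrounded by a vacant circuit. The outer boundary of that vacant component is
a contour in $Q_0$ which surrounds the origin and has its vacant side inside.

If this contour is trivial, the origin is closed. Otherwise
$\mathsf r=\mathsf l-4\le2k-4$. Its chain then has excess at most $-2$, and
$z_1$ is within distance $4km$ of the origin. By Lemma~\ref{lem:chain} the
total probability of these events is at most
\[
 q+\sum_{k\ge1}(9km)^2\,\kappa q\lambda^{-2}2^{-k}\le q+\kappa/\lambda,
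\]
which tends to $0$.
\end{proof}

\section{Conclusions}\label{sec:concl}

We have determined, in every dimension, the order of the obstacle density that
stops modified bootstrap percolation. The same volume $\lambda^{d-1}/p^d$
appears on both sides of the argument. It is the volume of a block of the
barrier, and it is the volume of the boundary layer in which an obstacle can
spoil a block during growth. For $d\ge3$ the law does not depend on the shape
of the obstacles. By Corollary~\ref{cor} it also governs the standard rule as
soon as an obstacle is thick enough to support a chimney.

The constants $c_0$ and $c_1$ do not match, and we have not shown that a single
constant separates growth from blocking. Our contour count in the plane treats
point obstacles only. It also remains open which power of the logarithm belongs
to the standard rule with obstacles that contain no cube of side two, such as
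the crosses considered in \cite{GHS}.

\end{document}
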